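\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Absolutely Continuous Spectrum on Unimodular Trees]{Stability and Genericity of Absolutely Continuous Spectrum on Unimodular Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Jacobi matrices on unimodular random trees and ask when absolutely continuous spectrum survives all small homogeneous perturbations. We show that it always does if the tree has at least three ends, and never does otherwise. In the first case the boundary values of the Green function are continuous under Benjamini--Schramm convergence. No independence, mixing, moment or regularity assumption is made, and the unperturbed operator may itself be strongly disordered. It follows that the Anderson model and quantum percolation on a regular tree have no absolutely continuous spectrum at a critical parameter, and that a generic invariant potential on a non-abelian free group, of any prescribed size, has purely absolutely continuous spectrum. We also extend Klein's theorem on pure absolute continuity to all uniformly small invariant potentials, away from finitely many energies.
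\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the absolutely continuous spectrum of statistically homogeneous Jacobi matrices on trees. This class contains the Anderson model on the Bethe lattice, adjacency operators of percolation clusters, and the local limits of sparse graphs with few short cycles. For background, see \cite{AL07, B25}.

We begin with the setting. Let $T$ be a locally finite tree with edge weights $a_{xy}=a_{yx}>0$ and a potential $V:T\to\R$. The associated \emph{Jacobi matrix} acts in $\ell^2(T)$ by
$$
(H\psi)(x)=\sum_{y\sim x}a_{xy}\psi(y)+V_x\psi(x).
$$
Let these data be random, together with a root $o\in T$. Their law $P$ is \emph{unimodular} if it satisfies the \emph{mass transport principle}
$$
\EE\sum_{x\in T}\varphi(H,o,x)=\EE\sum_{x\in T}\varphi(H,x,o)
$$
for every measurable, isomorphism invariant $\varphi\ge0$. For instance, a random potential on a free group whose law is shift invariant defines a unimodular law on the Cayley tree. Unimodular laws carry the \emph{Benjamini--Schramm topology}: $P_n\to P$ if, for each $R$, the ball of radius $R$ about the root, with its coefficients, converges in distribution.

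Let $\mu_o$ be the spectral measure of $H$ and $\delta_o$, and let $g(z)=\langle\delta_o,(H-z)^{-1}\delta_o\rangle$. For a Borel set $I\subseteq\R$, put
$$
M(P,I):=\EE\,\mu_{o,\mathrm{ac}}(I)=\frac1\pi\int_I\EE\,\im g(E+i0)\,dE .
$$
Then $M(P,I)>0$ means that $H$ has absolutely continuous spectrum in $I$ with positive probability, and $M(P,\R)=1$ means that the spectrum is almost surely purely absolutely continuous.

On $\Z$, absolutely continuous spectrum is unstable. Avila-Damanik \cite{AD05} showed that over any aperiodic ergodic base it is absent for generic continuous sampling functions, and Fang-Damanik-Guo \cite{FDG20} proved this for CMV matrices. On a regular tree of degree at least three, Klein \cite{K98} showed that it survives weak i.i.d.\ disorder. Other proofs and extensions are due to Aizenman-Sims-Warzel \cite{ASW06}, Froese-Hasler-Spitzer \cite{FHS07}, Keller-Lenz-Warzel \cite{KLW12} and Jak\v{s}i\'c-Last \cite{JL26}, and for Galton--Watson trees to Bordenave \cite{B15} and Arras-Bordenave \cite{AB23}.

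These results have two limitations. They perturb an explicitly solvable operator, and they require distinct branches of the tree to be independent or, in \cite{ASW06}, to have a joint law that dominates a multiple of the product law. Some hypothesis is needed, since an arbitrarily weak radial random potential removes all absolutely continuous spectrum \cite{ASW06}. This leaves the problem of whether homogeneity alone implies stability, and whether absolutely continuous spectrum is stable outside the weak disorder regime. The following theorem solves it in the unimodular category.

\begin{theorem}\label{t.cont}
For a unimodular law $P$, the following are equivalent.
\begin{enumerate}
\item[(i)] Almost surely, $T$ has at least three ends or $H$ has no absolutely continuous spectrum.
\item[(ii)] For all unimodular $P_n\to P$ and every bounded continuous $\phi:\C\to\R$,
$$
\EE_{P_n}\phi(g(E+i0))\to\EE_P\,\phi(g(E+i0))\quad\text{in }L^1_{\mathrm{loc}}(\R,dE).
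$$
\item[(iii)] For every Borel set $I$, the map $M(\cdot,I)$ is lower semi-continuous at $P$.
\end{enumerate}
\end{theorem}

Since $P$ need not be solvable or weakly disordered, the theorem also gives information about the classical models.

\begin{coro}\label{c.open}
Consider the regular tree of degree $K+1\ge3$, with $a\equiv1$.
\begin{enumerate}
\item[(a)] The single-site distributions for which the Anderson model has absolutely continuous spectrum in a given Borel set $I$ form a weakly open set. In particular, the coupling constants with this property form an open set, and at its boundary points there is no absolutely continuous spectrum in $I$.
\item[(b)] The set of $p\in[0,1]$ for which the cluster of the root in Bernoulli bond percolation has absolutely continuous spectrum with positive probability is relatively open. At its infimum $p_q$ the spectrum is almost surely singular.
\item[(c)] For every $\varepsilon>0$ there is $\delta>0$ such that the cluster of the root satisfies $M(P,\R)>1-\varepsilon$ in every automorphism invariant bond percolation with edge density at least $1-\delta$.
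\end{enumerate}
\end{coro}

By (a), the absolutely continuous spectrum found by Aizenman-Warzel \cite{AW13} and Aggarwal-Lopatto \cite{AL25} for distributions with a regular density persists for all nearby distributions, finitely supported ones included. Concerning (b), it is known that $p_q<1$ \cite{B15}, and Becker-Oltman \cite{BO26} recently showed that $p_q>1/K$.

Our second result concerns purity of the spectrum. Call $H_0$ \emph{periodic} if it is the lift of a Jacobi matrix on a finite connected graph to the universal cover.

\begin{theorem}\label{t.pure}
Let $H_0$ be periodic, with all degrees at least three. There is a finite set $\mathcal X\subset\R$ such that for every compact interval $I\subset\sigma(H_0)\setminus\mathcal X$ there is $\varepsilon>0$ with the following property. If $W$ is a random potential with $\|W\|_\infty\le\varepsilon$ and $(H_0,W,o)$ is unimodular, then almost surely $I\subset\sigma(H_0+W)$ and the spectrum of $H_0+W$ in $I$ is purely absolutely continuous.

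For the adjacency operator of the regular tree one can take $\mathcal X=\{0,\pm2\sqrt K\}$.
\end{theorem}

For independent potentials, statements of this kind are the results of \cite{K98, FHS07, KLW12}. The energy $0$ is not exceptional in Klein's theorem, but it has to be excluded here. Indeed, the potential equal to $\pm\varepsilon$ on the two sublattices, with a random overall sign, is invariant and opens the gap $(-\varepsilon,\varepsilon)$.

Our third result shows that the generic picture of \cite{AD05, FDG20} is reversed when $\Z$ is replaced by a free group $\FF_r$ of higher rank. Here $T$ is the Cayley tree and $a\equiv1$.

\begin{theorem}\label{t.generic}
Let $r\ge2$.
\begin{enumerate}
\item[(a)] For every $\lambda>0$, the measures for which $H$ almost surely has purely absolutely continuous spectrum form a dense $G_\delta$ set in the space of shift invariant Borel probability measures on $[-\lambda,\lambda]^{\FF_r}$.
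\item[(b)] Let $\FF_r$ act by homeomorphisms on a compact metric space $\Omega$, preserving a Borel probability measure $\beta$. For $f\in C(\Omega,\R)$, let $P_f$ be the law of the potential $V_x=f(x^{-1}\omega)$ under $\beta$. Then $\{f:M(P_f,\R)>0\}$ is open and non-empty. If the action is an inverse limit of actions on finite sets, then $\{f:M(P_f,\R)=1\}$ is residual.
\end{enumerate}
\end{theorem}

Part (a) includes those $\lambda$ for which the uniform i.i.d.\ potential has pure point spectrum \cite{AM93}. The last assertion of (b) concerns limit-periodic potentials.

\begin{remark}
The proof of Theorem~\ref{t.cont} starts from the idea behind the semi-continuity lemma of \cite{AD05, FDG20}. Convergence at complex energies is automatic, the mean-value property transfers it to averages over real energies, and a one-sided inequality then forces convergence in measure. On trees, Lyapunov exponents were combined with the strict Jensen inequality in \cite{ASW06}.

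We add two ingredients. First, we measure the Lyapunov exponent of the \emph{perturbed} operator along the non-backtracking walk defined by the currents of the \emph{unperturbed} one; such walks appear in the work of Anantharaman-Sabri \cite{AS19}. With this choice the one-sided inequality is saturated on the whole absolutely continuous spectrum of any background. Second, we traverse each edge in both directions. This makes the case of equality rigid and takes the place of independence. The proof of Theorem~\ref{t.pure} combines the same two ingredients with the hyperbolic weight function of \cite{FHS07}.
\end{remark}

\begin{remark}
The continuity in Theorem~\ref{t.cont} is in measure with respect to $E$; we make no claim at an individual energy. Also, radial potentials are in general not unimodular, so the radially periodic backgrounds treated in \cite{ASW06} are not all covered.
\end{remark}

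Section~\ref{s.2} collects identities for Green functions on trees. Theorem~\ref{t.cont} and Corollary~\ref{c.open} are proved in Section~\ref{s.3}, Theorem~\ref{t.pure} in Section~\ref{s.4}, and Theorem~\ref{t.generic} in Section~\ref{s.5}. Appendix~\ref{a.a} contains two elementary lemmas related to mass transport, and Appendix~\ref{a.b} states what we need about periodic operators.

\section{Preliminaries}\label{s.2}

We use the following standard facts about unimodular laws, which also hold for trees with additional marks \cite{AL07}. Unimodularity is preserved by weak limits, by adding marks that are equivariant functions of the given ones, and by passing to the cluster of the root in an invariant percolation. An equivariant property that holds almost surely at the root holds almost surely at all vertices. Finally, $H$ is almost surely essentially self-adjoint on the finitely supported vectors \cite[Section~3.2]{B25}.

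Let $\HH$ be the upper half-plane and $\overline\HH$ its closure in the Riemann sphere. From now on edges are directed. The \emph{successors} of $(x,y)$ are the edges $(y,u)$ with $u\ne x$. Let $T_{xy}$ be the component of $y$ in $T\setminus\{x\}$. For $z=E+i\eta\in\HH$, set
$$
\sigma_{xy}=a_{xy}^2\langle\delta_y,(H|_{T_{xy}}-z)^{-1}\delta_y\rangle\in\HH,\qquad D_x=V_x-z-\sum_{u\sim x}\sigma_{xu}.
$$
The Schur complement formula gives
\begin{equation}\label{e.rec}
g=\frac1{D_o},\qquad \sigma_{yx}(D_x+\sigma_{xy})=a_{xy}^2 .
\end{equation}
In particular, $\sigma_e$ is determined by the values of $\sigma$ on the successors of $e$. Write
$$
\gamma_{xy}=\im\sigma_{xy},\qquad S_x=\eta+\sum_{u\sim x}\gamma_{xu},\qquad t_{xy}=\frac{\gamma_{xy}}{S_x},\qquad p_{xy}=\frac{\sigma_{xy}\sigma_{yx}}{a_{xy}^2}.
$$
Since $S_x=-\im D_x$, we obtain from \eqref{e.rec} that
\begin{equation}\label{e.im}
\gamma_{yx}=a_{xy}^{-2}|\sigma_{yx}|^2(S_x-\gamma_{xy}).
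\end{equation}
Multiply this by the same identity for the reversed edge and divide by $S_xS_y$. This gives the first of the relations
\begin{equation}\label{e.pt}
|p_{xy}|^2(1-t_{xy})(1-t_{yx})=t_{xy}t_{yx},\qquad \sum_{y\sim x}t_{xy}\le1 .
\end{equation}
The variables $t_e$ lie in $[0,1]$, so \eqref{e.pt} remains meaningful in limits where the $\gamma_e$ tend to zero.

Call $E\in\R$ \emph{regular} for $H$ if all $\sigma_e$ and $D_x$ have finite non-zero boundary values at $E+i0$, and $E$ is not an eigenvalue of the restriction of $H$ to any finite subtree. Lebesgue almost every $E$ is regular. At a regular energy, \eqref{e.rec} and \eqref{e.im} hold with $\eta=0$. By Cramer's rule, the diagonal Green functions of all finite subtrees are then real, finite and non-zero.

At a regular energy, \eqref{e.im} shows that $S_x=0$ implies $S_y=0$ for all $y\sim x$. Thus either all $\sigma_e$ are real, or all $S_x$ are positive. In the second case we call $E$ \emph{conducting}, and \eqref{e.pt} holds. Moreover, \eqref{e.rec} and \eqref{e.im} give the symmetry
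\begin{equation}\label{e.m}
m_{xy}:=\sum_{u\sim x,\,u\ne y}\frac{\gamma_{xu}\gamma_{xy}}{|D_x|^2}=\frac{a_{xy}^2\gamma_{xy}\gamma_{yx}}{|a_{xy}^2-\sigma_{xy}\sigma_{yx}|^2}=m_{yx}.
\end{equation}

Suppose that $T$ has at least three ends. Its \emph{backbone} $B$ is the union of all bi-infinite simple paths. This is a subtree without leaves, and the components of $T\setminus B$ are finite. A vertex of degree at least three in $B$ is called a \emph{fork}. There is at least one fork.

\section{Continuity of the Absolutely Continuous Spectrum}\label{s.3}

The main task in this section is the implication (i)$\Rightarrow$(ii) of Theorem~\ref{t.cont}. Fix unimodular laws $P_n\to P$ and assume that $P$ satisfies (i).

Order the children of each vertex uniformly at random, so that vertices are labelled by finite words of integers. By Skorokhod's theorem we can realize operators $H^n$ and $H$ with laws $P_n$ and $P$ on one probability space, in such a way that almost surely each ball about the root in $T^n$ eventually coincides with that in $T$, and the coefficients converge. Let $X$ be the product of this space with $(\R,\frac{dE}{\pi(1+E^2)})$, and denote its points by $(\omega,E)$. We will prove the following.

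\begin{prop}\label{p.conv}
We have $g^n(E+i0)\to g(E+i0)$ in probability on $X$.
\end{prop}

Choose $\eta_n>0$ with $\eta_n\to0$ and $g^n(E+i\eta_n)-g^n(E+i0)\to0$ in probability. The family $Y_n=(\sigma^n_e,t^n_e)_e$, evaluated at $E+i\eta_n$, takes values in a countable product $\mathcal K$ of copies of $\overline\HH\times[0,1]$. (Absent edges are given a fixed value.) This space is compact and metrizable. By the compactness theorem for Young measures, every subsequence has a further subsequence along which, for some probability kernel $\kappa$ from $X$ to $\mathcal K$,
\begin{equation}\label{e.young}
\int_X\psi(\omega,E,Y_n)\to\int_X\int_{\mathcal K}\psi(\omega,E,Y)\,d\kappa_{\omega,E}(Y)
\end{equation}
for all bounded measurable $\psi$ that are continuous in $Y$. Fix such a subsequence.

We now work on $X\times\mathcal K$ with the measure on the right of \eqref{e.young}. The coordinates of $Y$ are denoted by $\sigma'_e,t'_e$, and $\EE'$ denotes integration against $\kappa_{\omega,E}$. Unprimed quantities refer to $H$ at $E+i0$. The rooted tree $T$ with the marks $(a,V,E,\sigma',t')$ is the limit in law of $T^n$ with the marks $(a^n,V^n,E,Y_n)$, so it is unimodular. Our aim is to show that $\sigma'=\sigma$. The first step is the mean-value property.

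\begin{lemma}\label{l.mean}
For almost every $(\omega,E)$, all edges $e_1,\dots,e_k$ of $T$, and every $F$ that is continuous on $\overline\HH^k$ and holomorphic in $\HH^k$,
$$
\EE'F(\sigma'_{e_1},\dots,\sigma'_{e_k})=F(\sigma_{e_1},\dots,\sigma_{e_k}).
$$
\end{lemma}

\begin{proof}
By separability we may fix $F$ and the labels $e_j$. Consider $\omega$ for which these are edges of $T$. Since finitely supported vectors form a core, we have strong resolvent convergence, and hence $\sigma^n_e(z+i\eta_n)\to\sigma_e(z)$ for $z\in\HH$. The functions $F(\sigma^n_{e_1}(z+i\eta_n),\dots,\sigma^n_{e_k}(z+i\eta_n))$ are therefore holomorphic, uniformly bounded and pointwise convergent in $\HH$. They are the Poisson integrals of their boundary values, and Poisson kernels span a dense subspace of $L^1(\R)$. So the boundary values converge weak-$*$ in $L^\infty(\R)$. Integrate against an arbitrary bounded function of $(\omega,E)$, apply dominated convergence in $\omega$, and compare with \eqref{e.young}.
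\end{proof}

\begin{lemma}\label{l.log}
Almost surely, $\sigma'_e\notin\{0,\infty\}$ for all $e$, and $\sigma'_e=\sigma_e$ whenever $\sigma_e$ is real. For a finite set $\Lambda$ of edges, let
$$
\Phi_\Lambda=\sum_{e\in\Lambda}(\log\sigma'_e-\log\sigma_e),
$$
with arguments in $[0,\pi]$. Then
$$
\EE'|\Phi_\Lambda|^2\le2\pi^2|\Lambda|^2,\qquad\EE'\Phi_\Lambda=0,\qquad\EE'e^{i\Phi_\Lambda}=1 .
$$
\end{lemma}

\begin{proof}
Given $b\in\R\cup\{\infty\}$, choose $F$ as in Lemma~\ref{l.mean}, with $k=1$, such that $F(b)=1$ and $|F|<1$ elsewhere. Apply that lemma to $F^j$ and let $j\to\infty$. We find that $\kappa\{\sigma'_e=b\}$ equals $1$ if $\sigma_e=b$ and $0$ otherwise. This proves the first sentence.

For $0<\delta<1$, the map $\zeta\mapsto(\zeta+i\delta)/(1-i\delta\zeta)$ sends $\overline\HH$ into a compact subset of $\HH$. Let $\Phi^\delta$ be obtained from $\Phi_\Lambda$ by applying this map to every $\sigma_e$ and $\sigma'_e$. Lemma~\ref{l.mean} gives $\EE'\Phi^\delta=\EE'(\Phi^\delta)^2=0$ and $\EE'e^{i\Phi^\delta}=1$. Hence
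$$
\EE'(\re\Phi^\delta)^2=\EE'(\im\Phi^\delta)^2\le\pi^2|\Lambda|^2 .
$$
Thus $\Phi^\delta$ is bounded in $L^2(\kappa)$, while $|e^{i\Phi^\delta}|\le e^{\pi|\Lambda|}$. Let $\delta\to0$.
\end{proof}

As the $\sigma'_e$ are finite, we may define $D'_x=V_x-E-\sum_u\sigma'_{xu}$ and $p'_{xy}=\sigma'_{xy}\sigma'_{yx}/a_{xy}^2\neq 0$. The second identity in \eqref{e.rec} and the relations \eqref{e.pt} are closed conditions away from $\infty$, so by \eqref{e.young} they hold for the primed variables.

Let $\mathcal A\subseteq X$ be the event that $E$ is conducting for $H$. Off $\mathcal A$ we have $\sigma'=\sigma$ by Lemma~\ref{l.log}, so we may assume that $\mathcal A$ has positive probability. On $\mathcal A$ the tree almost surely has at least three ends, by (i). By \eqref{e.pt}, $t_{xy}=0$ implies $t_{yx}=1$, and likewise for $t'$. Therefore Lemma~\ref{l.mtp}(b) shows that on $\mathcal A$,
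$$
0<t_e<1\quad\text{and}\quad 0<t'_e<1\qquad\text{for all edges $e$ of }B .
$$
Note also that $\gamma_e=0$ when $T_e$ is finite. For edges $e$ of $B$, put
$$
h_e=\log\frac{t'_e}{1-t'_e}-\log\frac{t_e}{1-t_e}.
$$
Then \eqref{e.pt} gives
\begin{equation}\label{e.hh}
h_{xy}+h_{yx}=2\log|p'_{xy}/p_{xy}| .
\end{equation}

\begin{lemma}\label{l.entropy}
Almost surely on $\mathcal A$, the following holds for every $x\in B$. If $x$ is a fork, then $h_{xy}=0$ for all its neighbors $y\in B$. If $x$ has exactly two neighbors $u,y$ in $B$, then $h_{xu}+h_{xy}=0$.
\end{lemma}

\begin{proof}
Define a probability measure $Q$ on marked trees with a distinguished path $(u,o,y)$ by
$$
\int\varphi\,dQ=\frac1Z\,\EE\Big[1_{\mathcal A}\sum_{\substack{u,y\sim o\\u\ne y}}\frac{\gamma_{ou}\gamma_{oy}}{|D_o|^2}\,\varphi(u,o,y)\Big].
$$
A weight is positive exactly when $u,o,y\in B$, and the weights sum to at most $S_o^2/|D_o|^2\le1$. So $0<Z\le1$. By \eqref{e.m} and mass transport,
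$$
\EE\Big[1_{\mathcal A}\sum_{u\sim o}m_{ou}\,\varphi(u,o)\Big]=\EE\Big[1_{\mathcal A}\sum_{y\sim o}m_{oy}\,\varphi(o,y)\Big]
$$
for all equivariant $\varphi\ge0$. Hence $h_{uo}$ and $h_{oy}$ have the same law under $Q$.

Set
$$
\rho(u,x,y)=\frac{t'_{xy}}{1-t'_{xu}}\cdot\frac{1-t_{xu}}{t_{xy}},\qquad\rho_1=\rho(u,o,y),\qquad\rho_2=\rho(y,o,u).
$$
Under $Q$, given the marked tree and $u$, the vertex $y$ is chosen with probability $t_{oy}/(1-t_{ou})$. Since $\sum_{y\ne u}t'_{oy}\le1-t'_{ou}$, we get $\int\rho_1\,dQ\le1$. By symmetry, $\int\rho_2\,dQ\le1$. We have $h_{ou}+h_{oy}=\log\rho_1+\log\rho_2$, so \eqref{e.hh} gives
\begin{equation}\label{e.cob}
h_{uo}-h_{oy}=2\log|p'_{uo}/p_{uo}|-\log\rho_1-\log\rho_2 .
\end{equation}

The weights in $Q$ depend only on $(\omega,E)$. By Lemma~\ref{l.log} with $\Lambda=\{(u,o),(o,u)\}$, the first term on the right of \eqref{e.cob} is therefore $Q$-integrable with mean zero. Since $-\log\rho_j\ge1-\rho_j$, the negative part of \eqref{e.cob} is integrable. By Lemma~\ref{l.cob}, the left side is then integrable with mean zero. Thus
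$$
0=\int(-\log\rho_1-\log\rho_2)\,dQ\ge\int(2-\rho_1-\rho_2)\,dQ\ge0,
$$
which forces $\rho_1=\rho_2=1$ $Q$-almost surely. Consequently, almost surely on $\mathcal A$, $\rho(u,x,y)=1$ for every path $(u,x,y)$ in $B$. This gives the second assertion.

If $x$ is a fork, we have $t'_{xy}/t_{xy}=(1-t'_{xu})/(1-t_{xu})$ for all distinct neighbors $u,y\in B$. There are at least three such neighbors, so $t'_{xy}/t_{xy}=c$ does not depend on $y$. Then $1-ct_{xu}=c(1-t_{xu})$, and $c=1$.
\end{proof}

\begin{lemma}\label{l.rigid}
Almost surely on $\mathcal A$, we have $\sigma'_e=\sigma_e$ for every edge $e$ that starts at a fork.
\end{lemma}

\begin{proof}
For edges leaving $B$ this follows from Lemma~\ref{l.log}. In particular, for $v\in B$ the real number
$$
U_v=V_v-E-\sum_{u\sim v,\,u\notin B}\sigma_{vu}
$$
does not change when $\sigma$ is replaced by $\sigma'$.

Let $x$ be a fork and $y\in B$ a neighbor of $x$. By Lemma~\ref{l.mtp}(a), there is a simple path $x=x_0$, $y=x_1,\dots,x_k$ in $B$ that ends at a fork and has no fork in its interior. Let $\Lambda$ consist of its $2k$ directed edges. Summing \eqref{e.hh} along the path and using Lemma~\ref{l.entropy}, we get $\re\Phi_\Lambda=0$. So $i\Phi_\Lambda$ is a real random variable with $\EE'e^{i\Phi_\Lambda}=1=e^{\EE' i\Phi_\Lambda}$. By strict convexity, $\Phi_\Lambda=0$. Hence
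\begin{equation}\label{e.Pi}
\Pi_y:=\prod_{j=1}^kp_{x_{j-1}x_j}=\prod_{j=1}^kp'_{x_{j-1}x_j}.
\end{equation}

It remains to see that these products determine $\sigma_{xy}$. Put $a_j=a_{x_{j-1}x_j}$, $\xi_j=\sigma_{x_{j-1}x_j}$ and $\tilde\xi_j=a_j^2/\sigma_{x_jx_{j-1}}$, so that $\Pi_y=\prod_j\xi_j/\tilde\xi_j$. By \eqref{e.rec}, $\tilde\xi_1=D_x+\xi_1$, and both sequences solve the recursion
$$
\zeta_j=\frac{a_j^2}{U_{x_j}-\zeta_{j+1}},\qquad1\le j<k .
$$
Let $(A_j)$ be the solution with $A_k=0$. For $j<k$, the number $A_j/a_j^2$ is a diagonal Green function of the finite tree formed by $x_j,\dots,x_{k-1}$ and the components of $T\setminus B$ attached to them. So $A_j$ is well defined. Every solution satisfies $\zeta_j-A_j=a_j^{-2}A_j\zeta_j(\zeta_{j+1}-A_{j+1})$, and therefore $\zeta_1-A_1=c\,\zeta_1\cdots\zeta_k$ with $c$ independent of the solution. Writing $A^y$ for $A_1$, we conclude that
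$$
\sigma_{xy}-A^y=\Pi_y\,(D_x+\sigma_{xy}-A^y).
$$
Since $D_x\ne0$, we have $\Pi_y\ne1$. With $\theta_y=\Pi_y/(1-\Pi_y)$ this becomes
\begin{equation}\label{e.affine}
\sigma_{xy}=A^y+\theta_yD_x .
\end{equation}
Summing over the neighbors $y\in B$ of $x$ gives
\begin{equation}\label{e.D}
\Big(1+\sum_y\theta_y\Big)D_x=U_x-\sum_yA^y .
\end{equation}
The right side is the reciprocal of a diagonal Green function of a finite subtree, so it is not zero. Hence $1+\sum_y\theta_y\ne0$.

The same computation applies to $\sigma'$, with the same $A^y$ and, by \eqref{e.Pi}, the same $\theta_y$. Thus \eqref{e.D} gives $D'_x=D_x$, and then \eqref{e.affine} gives $\sigma'_{xy}=\sigma_{xy}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.conv}]
If $\sigma'_e\ne\sigma_e$, then by \eqref{e.rec} the same is true for some successor of $e$, and hence for all edges of an infinite ray. On $\mathcal A$ this is impossible by Lemmas~\ref{l.mtp}(a) and \ref{l.rigid}. So $\sigma'=\sigma$ almost surely. Take for $\psi$ in \eqref{e.young} the spherical distance between $\sigma_e$ and the corresponding coordinate of $Y$. This shows that $\sigma^n_e(E+i\eta_n)\to\sigma_e(E+i0)$ in probability along our subsequence. Since every subsequence contains such a subsequence, the full sequence converges. The claim follows from $g=1/D_o$ and the choice of $\eta_n$.
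\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cont}]
Proposition~\ref{p.conv} and bounded convergence show that (i) implies (ii).

Assume (ii) and apply it to $\phi_R(\zeta)=\min\{|\im\zeta|,R\}$. We get
$$
\liminf_nM(P_n,I)\ge\frac1\pi\int_{I\cap[-R,R]}\EE_P\,\phi_R(g(E+i0))\,dE .
$$
Letting $R\to\infty$ yields (iii).

Finally, suppose that (i) fails. If $T$ has at most two ends, delete each edge independently with probability $1/n$ and keep the component of the root. Otherwise do nothing. The resulting laws $P_n$ are unimodular and converge to $P$. A tree with at most two ends has only countably many rays, so the deletion leaves only finite components. Hence $M(P_n,\R)$ equals the expectation of $\mu_{o,\mathrm{ac}}(\R)$ over the event that $T$ has at least three ends. This number is independent of $n$ and strictly less than $M(P,\R)$, so (iii) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.open}]
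In (a) and (b), the law $P$ depends continuously on the single-site distribution and on $p$, respectively. Condition (i) holds, because the regular tree and, almost surely, its infinite Bernoulli clusters have infinitely many ends. So the sets in question are open by (iii). The set in (b) does not contain $0$, and hence does not contain its infimum. In (c), as the edge density tends to one, the law of the cluster converges to that of the full tree, for which $M(\cdot,\R)=1$. Apply (iii) again.
\end{proof}

\section{Pure Absolute Continuity at Weak Disorder}\label{s.4}

In this section we derive Theorem~\ref{t.pure} from a moment bound, Proposition~\ref{p.moment} below. Let $\mathcal X$ be the set from Lemma~\ref{l.per}. Fix a compact interval $I\subset\sigma(H_0)\setminus\mathcal X$ and an exponent $\alpha>1$. Constants may depend on $H_0$, $I$ and $\alpha$.

Let $E\in I$, $0<\eta\le\varepsilon$ and $\|W\|_\infty\le\varepsilon$. The symbols $\sigma_e,\gamma_e,D_x,p_e,m_e$ refer to $H_0$ at $E+i0$. They are continuous in $E$, and $\gamma_e,m_e$ lie between two positive constants. Let $\sigma^W_e$ refer to $H_0+W$ at $E+i\eta$. With $e'$ running over the successors of $e$, put
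$$
w_e=\frac{\sigma^W_e-\re\sigma_e}{\gamma_e},\qquad\Gamma_e=\sum_{e'}\gamma_{e'},\qquad q_{ee'}=\frac{\gamma_{e'}}{\Gamma_e},\qquad\hat w_e=\sum_{e'}q_{ee'}w_{e'} .
$$
Then $w_e\in\HH$, and for $e=(x,y)$ the recursion \eqref{e.rec} reads
\begin{equation}\label{e.R}
w_e=R_e(\hat w_e+v_e),\qquad v_e=\frac{i\eta-W_y}{\Gamma_e},
\end{equation}
where
$$
R_e(w)=\frac1{\gamma_e}\Big(\frac{a_e^2}{a_e^2/\sigma_e-\Gamma_e(w-i)}-\re\sigma_e\Big).
$$
Since $a_e^2/\sigma_e+i\Gamma_e$ is real, $R_e$ is an automorphism of $\HH$. It fixes $i$, and $R_e'(i)=\sigma_e^2/|\sigma_e|^2$ by \eqref{e.im}.

\begin{lemma}\label{l.rot}
For every $E\in I$, every vertex $x$ has a neighbor $y$ such that $i$ is the only fixed point of $R_{xy}\circ R_{yx}$ in $\overline\HH$.
\end{lemma}

\begin{proof}
The composition is a rotation about $i$ with multiplier $p_{xy}^2/|p_{xy}|^2$, so it suffices to find $y$ with $p_{xy}\notin\R$. By \eqref{e.rec}, $1/p_{xy}=1+D_x/\sigma_{xy}$. If all $p_{xy}$ were real, then $V_x-E=D_x+\sum_y\sigma_{xy}$ would be a real multiple of the non-real number $D_x$. This would give $E=V_x$, but $V_x\in\mathcal X$.
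\end{proof}

Following \cite{FHS07}, consider
$$
\chi(w)=\frac{|w-i|^2}{\im w}=\frac{|w|^2+1}{\im w}-2 ,
$$
which is invariant under each $R_e$. The second expression shows that
\begin{equation}\label{e.chi}
\frac1{\im w}\le\chi(w)+2,\qquad\chi(w+v)\le\chi(w)+2|v|(\chi(w)+2)
\end{equation}
for $\im v\ge0$ and $|v|\le1$. With $b(w)=(w-i)/\im w$, expanding the square gives
\begin{equation}\label{e.var}
\sum_{e'}q_{ee'}\chi(w_{e'})-\chi(\hat w_e)=\sum_{e'}q_{ee'}\im w_{e'}\,|b(w_{e'})-b(\hat w_e)|^2\ge0 .
\end{equation}
Define
$$
\Delta_e=\sum_{e'}q_{ee'}\chi(w_{e'})^\alpha-\chi(w_e)^\alpha,\qquad\Delta(x)=\sum_{u\sim x}m_{ux}\Delta_{(u,x)},
$$
and
$$
\Psi(x)=\Delta(x)+\sum_{y\sim x}\frac{\Delta(y)}{\deg y}.
$$
Let $\mathcal S(x)$ consist of $x$ and its neighbors, and let $N(x)$ be the maximum of $\chi(w_e)$ over the edges that start in $\mathcal S(x)$. The next lemma is deterministic.

\begin{lemma}\label{l.local}
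There are $c,\varepsilon>0$ such that, for all $E,\eta,W$ as above, $N(x)\ge1$ implies $\Psi(x)\ge cN(x)^\alpha$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of data with $\varepsilon\to0$, $N=N(x)\ge1$ and $\limsup\Psi(x)/N^\alpha\le0$. By periodicity and compactness we may assume that $x$ is fixed and that $E$ converges in $I$. For the finitely many edges involved we may also assume that $w_e$ and $\hat w_e$ converge in $\overline\HH$, and that $\chi(w_e)/N\to\ell_e$ and $\chi(\hat w_e)/N\to\hat\ell_e$.

Let $e$ end in $\mathcal S(x)$. By \eqref{e.R}--\eqref{e.var}, with the limiting values of $q_{ee'}$,
\begin{equation}\label{e.chain}
\ell_e\le\hat\ell_e\le\sum_{e'}q_{ee'}\ell_{e'}\le\Big(\sum_{e'}q_{ee'}\ell_{e'}^\alpha\Big)^{1/\alpha}.
\end{equation}
So $\lim\Delta_e/N^\alpha\ge0$. Now $\Psi(x)$ is a combination of these $\Delta_e$ with coefficients bounded below by a positive constant. Hence equality holds throughout \eqref{e.chain}, and by strict convexity $\ell_{e'}=\hat\ell_e=\ell_e$ for all successors $e'$ of $e$. As the degrees are at least three, any two edges starting at the same vertex have a common predecessor. Also, the successors of $(x,y)$ start at $y$. It follows that all these limits coincide, and by the definition of $N$ they equal $1$.

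Consequently \eqref{e.var} gives $\im w_{e'}|b(w_{e'})-b(\hat w_e)|^2=o(N)$, whereas $\im w_{e'}|b(w_{e'})|^2=\chi(w_{e'})\sim N$. Thus $b(\hat w_e)/b(w_{e'})\to1$. Since $w-i=\chi(w)/\overline{b(w)}$, we obtain
$$
\frac{w_{e'}-i}{\hat w_e-i}\to1 .
$$
So for each $y\in\mathcal S(x)$ there is $\zeta_y\in\overline\HH$ that is the common limit of all $w_e$ with $e$ starting at $y$ and all $\hat w_e$ with $e$ ending at $y$. By \eqref{e.R}, at the limiting energy,
$$
\zeta_x=R_{xy}(\zeta_y),\qquad\zeta_y=R_{yx}(\zeta_x)\qquad\text{for all }y\sim x .
$$
Lemma~\ref{l.rot} yields $\zeta_x=i$. Hence $\chi(w_{xy})\to0$, which contradicts $\chi(w_{xy})\sim N\ge1$.
\end{proof}

\begin{prop}\label{p.moment}
There are $\varepsilon,C>0$ such that, if $(H_0,W,o)$ is unimodular and $\|W\|_\infty\le\varepsilon$, then
$$
\EE\sum_{y\sim o}\big(\im\sigma^W_{oy}(E+i\eta)\big)^{-\alpha}\le C\qquad\text{for all }E\in I,\ 0<\eta\le\varepsilon .
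$$
\end{prop}

\begin{proof}
For fixed $\eta>0$ we have $|\sigma^W_e|\le a_e^2/\eta$. By \eqref{e.rec} and \eqref{e.im}, all $w_e$ then lie in a deterministic compact subset of $\HH$, so the expectations below are finite. We have $m_{ux}\,q_{(u,x)(x,y)}=\gamma_{xu}\gamma_{xy}/|D_x|^2$. Therefore \eqref{e.m} gives
$$
\Delta(x)=\sum_{y\sim x}m_{xy}\big(\chi(w_{xy})^\alpha-\chi(w_{yx})^\alpha\big).
$$
The summand is antisymmetric in $(x,y)$. By mass transport, $\EE\Delta(o)=0$ and $\EE\Psi(o)=2\EE\Delta(o)=0$. If $N(o)<1$, then $|\Psi(o)|\le C$ by \eqref{e.R}--\eqref{e.var}. Lemma~\ref{l.local} now gives
$$
c\,\EE\big[N(o)^\alpha;\,N(o)\ge1\big]\le C ,
$$
and the claim follows from the first inequality in \eqref{e.chi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.pure}]
The set $\sigma(H_0)\setminus\mathcal X$ is open, so after enlarging $I$ it suffices to treat the interior of $I$. Take $\alpha=2$. The Green function of $H_0+W$ satisfies $|g|\le1/\im\sigma^W_{oy}$ for $y\sim o$. By Proposition~\ref{p.moment} and Fatou's lemma, almost surely
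$$
\liminf_{\eta\downarrow0}\int_I|g(E+i\eta)|^2\,dE<\infty .
$$
Since $\pi^{-1}\im g(E+i\eta)\,dE$ converges weakly to $\mu_o$, this measure has an $L^2$ density on the interior of $I$. Fatou's lemma also shows that almost surely $\im\sigma^W_{oy}(E+i0)>0$ for almost every $E\in I$, so the density is positive almost everywhere. By unimodularity the same holds at every vertex. The statement about the regular tree is part of Lemma~\ref{l.per}.
\end{proof}

\section{Generic Absolutely Continuous Spectrum}\label{s.5}

Semi-continuity shows that pure absolute continuity is a $G_\delta$ property. What is left is density, and this is supplied by periodic potentials.

\begin{proof}[Proof of Theorem~\ref{t.generic}]
The Cayley tree of $\FF_r$ has infinitely many ends. The associated unimodular law depends continuously on the invariant measure in (a), and on $f$ in (b). By Theorem~\ref{t.cont}, $M=M(\cdot,\R)$ is therefore lower semi-continuous on both spaces. Hence $\{M>0\}$ is open, and
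$$
\{M=1\}=\bigcap_{n\ge1}\{M>1-\tfrac1n\}
$$
is a $G_\delta$ set.

A potential with a finite orbit under the shift is invariant under a subgroup of finite index. It thus defines a periodic operator on a regular tree, which has purely absolutely continuous spectrum by Theorem~\ref{t.known}(a) and (b). Part (a) now follows from Theorem~\ref{t.known}(c).

In part (b), we have $M=1$ at $f=0$. If the action is an inverse limit of finite actions, the functions that factor through one of these are dense in $C(\Omega,\R)$, and their potentials have finite orbits. So $\{M=1\}$ is dense.
\end{proof}

\begin{appendix}

\section{Two Lemmas Related to Mass Transport}\label{a.a}

The arguments in this appendix are of a familiar type; compare \cite{AL07}. We give them in the form used above.

\begin{lemma}\label{l.mtp}
Consider a unimodular marked tree, and an event, independent of the choice of root, on which it has at least three ends. Almost surely on this event the following hold.
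\begin{enumerate}
\item[(a)] Every infinite ray contains a fork.
\item[(b)] Let $t_e\in[0,1]$ be equivariant marks on the edges of $B$ such that $\sum_yt_{xy}\le1$ for all $x$, and such that $t_{xy}=0$ implies $t_{yx}=1$. Then $0<t_e<1$ for all edges $e$ of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every ray eventually lies in $B$. Suppose a ray in $B$ contains no fork. Since $B$ is not a line, its backward extension in $B$ reaches a first fork. Let each vertex of such a ray send unit mass to that fork. Every vertex sends at most one unit, while the fork receives infinite mass. By mass transport this has probability zero.

(b) Let $\mathrm{out}(x)$ and $\mathrm{in}(x)$ count the edges $e$ of $B$ with $t_e=1$ that start and end at $x$, respectively. Then $\mathrm{out}(x)\le1$. If $t_{xy}=1$, every other neighbor $u\in B$ of $x$ has $t_{xu}=0$, and hence $t_{ux}=1$. So for $x\in B$,
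$$
\mathrm{in}(x)\ge(\deg_Bx-1)\,\mathrm{out}(x)\ge\mathrm{out}(x).
$$
By mass transport $\mathrm{in}(o)$ and $\mathrm{out}(o)$ have the same finite mean, so equality holds at every vertex. Thus a vertex with $\mathrm{out}(x)=1$ has degree two in $B$, and both of its neighbors in $B$ again have $\mathrm{out}=1$. Since $B$ is connected and is not a line, there is no such vertex. So no $t_e$ equals $1$, and therefore none equals $0$.
\end{proof}

\begin{lemma}\label{l.cob}
Let $\xi$ and $\xi'$ be real random variables with the same law. If the negative part of $\xi-\xi'$ is integrable, then $\xi-\xi'$ is integrable and has mean zero.
\end{lemma}

\begin{proof}
Truncate both variables at $\pm n$. The difference of the truncations has mean zero. Its positive and negative parts increase to those of $\xi-\xi'$ as $n\to\infty$. Apply monotone convergence.
\end{proof}

\section{Periodic Jacobi Matrices on Trees}\label{a.b}

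We use the following published results.

\begin{theorem}\label{t.known}
\leavevmode
\begin{enumerate}
\item[(a)] {\rm(Avni-Breuer-Simon \cite{ABS20})} For a periodic Jacobi matrix on a tree without leaves, the functions $\sigma_e(z)$ are algebraic, and there is no singular continuous spectrum.
\item[(b)] {\rm(Aomoto \cite{A91}; see also \cite{ABS20})} A periodic Jacobi matrix on an infinite regular tree has no eigenvalues.
\item[(c)] {\rm(Bowen \cite{B03})} If $J$ is a compact metric space, the shift invariant probability measures on $J^{\FF_r}$ with finite support are weakly dense among all shift invariant Borel probability measures.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l.per}
Let $H_0$ be periodic, with all degrees at least three. There is a finite set $\mathcal X$, containing the values of $V$, such that $\sigma(H_0)\setminus\mathcal X$ is open and every $\sigma_e(E+i0)$ is continuous and has positive imaginary part on it. For the adjacency operator of the regular tree of degree $K+1$, the set $\mathcal X=\{0,\pm2\sqrt K\}$ has these properties.
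\end{lemma}

\begin{proof}
There are finitely many distinct functions $\sigma_e$ and $D_x$. They are algebraic and not identically zero. So off a finite set $\mathcal X$, they continue analytically across $\R$ and do not vanish. On each component of $\R\setminus\mathcal X$, the function $\im\sigma_e(E+i0)$ is again algebraic, so it vanishes identically or has finitely many zeros. Add these isolated zeros and the values of $V$ to $\mathcal X$.

If all $\sigma_e$ are real on a component, then all diagonal Green functions $1/D_x$ are real analytic there, and the component is disjoint from the spectrum. Otherwise its regular energies are conducting, and it lies in the spectrum. With the root chosen uniformly in a fundamental domain, $H_0$ is unimodular, and $B=T$. So \eqref{e.pt} and Lemma~\ref{l.mtp}(b) show that every $\im\sigma_e$ is positive at these energies, and hence on the whole component.

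For the regular tree, $\sigma_e(E+i0)=(-E+i\sqrt{4K-E^2})/(2K)$ on the spectrum $[-2\sqrt K,2\sqrt K]$.
\end{proof}

\end{appendix}

\begin{thebibliography}{99}

\bibitem{AL25} A.\ Aggarwal, P.\ Lopatto, Mobility edge for the Anderson model on the Bethe lattice, preprint (2025).

\bibitem{AM93} M.\ Aizenman, S.\ Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \textit{Comm.\ Math.\ Phys.} \textbf{157} (1993), 245--278.

\bibitem{ASW06} M.\ Aizenman, R.\ Sims, S.\ Warzel, Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs, \textit{Probab.\ Theory Related Fields} \textbf{136} (2006), 363--394.

\bibitem{AW13} M.\ Aizenman, S.\ Warzel, Resonant delocalization for random Schr\"odinger operators on tree graphs, \textit{J.\ Eur.\ Math.\ Soc.} \textbf{15} (2013), 1167--1222.

\bibitem{AL07} D.\ Aldous, R.\ Lyons, Processes on unimodular random networks, \textit{Electron.\ J.\ Probab.} \textbf{12} (2007), 1454--1508.

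\bibitem{AS19} N.\ Anantharaman, M.\ Sabri, Quantum ergodicity on graphs: from spectral to spatial delocalization, \textit{Ann.\ of Math.} \textbf{189} (2019), 753--835.

\bibitem{A91} K.\ Aomoto, Point spectrum on a quasi homogeneous tree, \textit{Pacific J.\ Math.} \textbf{147} (1991), 231--242.

\bibitem{AB23} A.\ Arras, C.\ Bordenave, Existence of absolutely continuous spectrum for Galton--Watson random trees, \textit{Comm.\ Math.\ Phys.} \textbf{403} (2023), 495--527.

\bibitem{AD05} A.\ Avila, D.\ Damanik, Generic singular spectrum for ergodic Schr\"odinger operators, \textit{Duke Math.\ J.} \textbf{130} (2005), 393--400.

\bibitem{ABS20} N.\ Avni, J.\ Breuer, B.\ Simon, Periodic Jacobi matrices on trees, \textit{Adv.\ Math.} \textbf{370} (2020), 107241.

\bibitem{BO26} S.\ Becker, I.\ Oltman, Quantum percolation conjecture on regular trees, arXiv:2609.38017.

\bibitem{B15} C.\ Bordenave, On quantum percolation in finite regular graphs, \textit{Ann.\ Henri Poincar\'e} \textbf{16} (2015), 2465--2497.

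\bibitem{B25} C.\ Bordenave, Sparse graphs and their Benjamini--Schramm limits: a spectral tour, arXiv:2510.10299.

\bibitem{B03} L.\ Bowen, Periodicity and circle packings of the hyperbolic plane, \textit{Geom.\ Dedicata} \textbf{102} (2003), 213--236.

\bibitem{FDG20} L.\ Fang, D.\ Damanik, S.\ Guo, Generic spectral results for CMV matrices with dynamically defined Verblunsky coefficients, \textit{J.\ Funct.\ Anal.} \textbf{279} (2020), 108803.

\bibitem{FHS07} R.\ Froese, D.\ Hasler, W.\ Spitzer, Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem, \textit{Comm.\ Math.\ Phys.} \textbf{269} (2007), 239--257.

\bibitem{JL26} V.\ Jak\v{s}i\'c, Y.\ Last, Extended states on the Bethe lattice revisited, arXiv:2610.11611.

\bibitem{KLW12} M.\ Keller, D.\ Lenz, S.\ Warzel, Absolutely continuous spectrum for random operators on trees of finite cone type, \textit{J.\ Anal.\ Math.} \textbf{118} (2012), 363--396.

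\bibitem{K98} A.\ Klein, Extended states in the Anderson model on the Bethe lattice, \textit{Adv.\ Math.} \textbf{133} (1998), 163--184.

\end{thebibliography}

\end{document}
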